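\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The Muskat problem with arbitrary monotone data]{On the Two-Dimensional Muskat Problem\\ with Arbitrary Monotone Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interface between two fluids of equal viscosity and different densities in a two-dimensional porous medium. We prove that the evolution is a contraction in $L^2$ on monotone interfaces, whatever their slope or regularity. Consequently every bounded monotone initial interface, jumps allowed, generates a unique global monotone weak solution, which becomes classical instantly and converges to an explicit profile. In particular, the weak solutions of Deng, Lei and Lin are unique. The contraction also holds for graphs whose tangent directions lie within a right angle. In that class, each obtuse or right corner has a unique evolution, which is self-similar up to a translation and attracts all solutions with the same slopes at infinity. The proof rests on a new inequality for the linearized operator, obtained by intersecting the interface with straight lines.
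\end{abstract}

\maketitle

\section{Introduction}

The Muskat problem \cite{Muskat} concerns two immiscible incompressible fluids filtering through a porous medium. In two dimensions the same equations govern a vertical Hele-Shaw cell \cite{ST}. We assume that the viscosities are equal and neglect surface tension. In suitable units, Darcy's law, incompressibility and conservation of mass read
\begin{equation}\label{Darcy}
u=-\nabla p-(0,\rho),\qquad \nabla\cdot u=0,\qquad \rho_t+u\cdot\nabla\rho=0 .
\end{equation}
The density equals $\rho^2$ below the graph $y=f(x,t)$ and $\rho^1$ above it. We work in the stable regime and normalize $\rho^2-\rho^1=2\pi$. For smooth interfaces, \eqref{Darcy} reduces to the contour equation \cite{CG07}
\begin{equation}\label{CDE}
\begin{split}
&f_t=PV\int_\rr\frac{(f_x(x,t)-f_x(x-\alpha,t))\,\alpha}{\alpha^2+(f(x,t)-f(x-\alpha,t))^2}\,d\alpha,\\
&f(x,0)=f_0(x).
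\end{split}
\end{equation}

We recall the results closest to ours. Equation \eqref{CDE} is locally well posed for smooth data \cite{CG07}. The same is true in several critical spaces, such as $H^{3/2}$, $C^1$ and $B^{1+1/p}_{p,1}$ \cite{AN,CNX,AMW}, all of which exclude corners. Small data give global solutions \cite{CCGS,CGSV,CL}, while large graphs may turn over and then lose smoothness \cite{CCFGL,CCFG}. Deng, Lei and Lin \cite{DLL} found a class of large data for which turning does not occur. They proved that bounded monotone Lipschitz data admit global weak solutions, which stay monotone and Lipschitz. Cameron \cite{Cam} then constructed global classical solutions for $f_0\in W^{1,\infty}$ with
\begin{equation}\label{beta}
\beta(f_0):=(\sup f_0')\,(\sup(-f_0'))<1,
\end{equation}
and proved their uniqueness when $f_0\in C^{1,\epsilon}$. Xu, Cameron, Chen, Hu and Nguyen \cite{XCCHN} obtained local existence and uniqueness of classical solutions for $W^{1,\infty}$ data under a localized form of \eqref{beta}. For corners with small slopes, self-similar solutions were constructed in \cite{GGNP}, and the motion of the corners was described in \cite{GGHP}.

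The work \cite{DLL} leaves three natural questions. Are its weak solutions unique? Is monotonicity alone enough, with no bound on the slope? What is the behavior for large time? The second question includes the basic example of a step, in which the fluids are initially separated by a vertical segment. Such data are supercritical for \eqref{CDE}. To our knowledge, no well-posedness theory covers them, and the uniqueness of the weak solutions of \cite{DLL} has remained open. We answer all three questions.

Define the convex sets
\begin{align*}
\KK_\infty&=\{f:\rr\to\rr \text{ bounded and nonincreasing}\},\\
\KK_L&=\{f\in W^{1,\infty}(\rr):\ -L\le f'\le 1/L\},\qquad 0<L<\infty .
\end{align*}
In each of them the tangent directions lie within a right angle. Nondecreasing data are covered by the reflection $x\to-x$. Since elements of $\KK_\infty$ may jump, weak solutions are defined through the original system \eqref{Darcy}; see Section 2. For Lipschitz graphs this is the notion used in \cite{DLL}. We say that a solution is \emph{in} $\KK_L$ if $f(\cdot,t)\in\KK_L$ for every $t$. Our main theorem is the following.

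\begin{thm}\label{MAIN}
Let $0<L\le\infty$, $f_0\in\KK_L$ and $H=\sup f_0-\inf f_0$. There is exactly one global weak solution in $\KK_L$ with initial data $f_0$. Moreover:
\begin{enumerate}
\item[(i)] Any two weak solutions $f,g$ in $\KK_L$ on $[0,T]$ satisfy
\begin{equation}\label{contr}
\|f(t)-g(t)\|_{L^2(\rr)}\le\|f_0-g_0\|_{L^2(\rr)},\qquad 0\le t\le T .
\end{equation}
\item[(ii)] The solution is classical for $t>0$. It belongs to $C^1(\rr\times(0,\infty))$, $f_{xx}(\cdot,t)$ is bounded, and
\[
\|f_x(t)\|_{L^\infty}\le 16H/t .
\]
\item[(iii)] If $f_0$ is nonincreasing, with limits $a$ at $-\infty$ and $b$ at $+\infty$, then $f(\cdot,t)$ has the same limits, and
\[
\lim_{t\to\infty}\ \sup_{x\in\rr}\Big|f(x,t)-\frac{a+b}2+\frac{a-b}{\pi}\arctan\frac{x}{\pi t}\Big|=0 .
\]
\end{enumerate}
\end{thm}

\begin{rem}
Uniqueness holds among all weak solutions that remain in $\KK_L$, with no further regularity or energy condition. We make no claim about solutions that leave this class, such as mixing solutions. Applying \eqref{contr} to translates of one solution shows that every seminorm $\|f(t)\|_{\dot H^s}$, $0<s\le1$, is nonincreasing.
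\end{rem}

The method also treats graphs of linear growth, such as an infinite corner. The distant parts of such a graph may induce an infinite uniform velocity, which has to be removed by a change of frame. Let $\LL_L$ be the set of all Lipschitz functions with $-L\le f'\le1/L$. For $f_0\in\LL_L$ with $f_0(0)=0$, put
\[
z_f(x)=x+if(x),\qquad c_R=c_R[f_0]=\int_1^R\Big(\frac1{z_{f_0}(\xi)}+\frac1{z_{f_0}(-\xi)}\Big)d\xi,
\]
and consider
\begin{equation}\label{REN}
f_t=\lim_{R\to\infty}\pa_x\Big[\int_{|\xi|<R}\arctan\frac{f(x,t)-f(\xi,t)}{x-\xi}\,d\xi+\im(c_Rz_f)\Big].
\end{equation}
The last term contributes $\im c_R+(\re c_R)f_x$, which is a uniform translation. Without it, \eqref{REN} is \eqref{CDE}. A \emph{solution in} $\LL_L$ is a continuous distributional solution with $f(\cdot,0)=f_0$, $f(\cdot,t)\in\LL_L$, and $|f-f_0|\le C_T\jb{x}^{3/4}$ on each interval $[0,T]$. The exponent $3/4$ is chosen for convenience.

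\begin{thm}\label{CORNER}
Let $0<L<\infty$ and $f_0\in\LL_L$, $f_0(0)=0$. Then \eqref{REN} has exactly one global solution in $\LL_L$.
\begin{enumerate}
\item[(i)] If $f_0(x)=p_\pm x$ for $\pm x\ge0$, then
\[
f(x,t)=t\,\Phi\Big(\frac xt+\re\kappa\,\log t\Big)+\im\kappa\ t\log t,\qquad \kappa=\frac1{1+ip_+}-\frac1{1+ip_-} .
\]
The profile $\Phi$ depends only on $p_\pm$, and $\Phi''$ is bounded if $1+p_-p_+>0$.
\item[(ii)] If $f_0(x)/x\to p_\pm$ as $x\to\pm\infty$, then, locally uniformly in $x$,
\[
t^{-1}f(tx-t\re c_t,\,t)-\im c_t\longrightarrow\Phi(x)\qquad\text{as }t\to\infty .
\]
\end{enumerate}
\end{thm}

Part (i) applies whenever $1+p_-p_+\ge0$, that is, to every corner that is not acute. The translation of order $t\log t$ was found for small corners in \cite{GGHP}.

Both theorems come from one inequality. Write
\[
F=\frac{f(x)-f(\xi)}{x-\xi},\qquad V=\frac{v(x)-v(\xi)}{x-\xi}.
\]
A perturbation $v$ evolving by the linearization of \eqref{CDE} at $f$ formally satisfies $\frac12\frac d{dt}\|v\|_{L^2}^2=-Q_f(v)$, where
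\begin{equation}\label{Qdef}
Q_f(v)=\lim_{R\to\infty}\int_{|\xi|<R}\int_\rr\frac{V\,v'(x)}{1+F^2}\,dx\,d\xi .
\end{equation}

\begin{thm}\label{KEY}
For every Lipschitz function $f$ and every compactly supported Lipschitz function $v$,
\[
Q_f(v)\ge\frac12\iint_{\rr^2}V^2\,\frac{1+f'(x)f'(\xi)}{(1+F^2)^2}\,dx\,d\xi .
\]
\end{thm}

This is not a pointwise bound. The kernel of $Q_f$, given in \eqref{Qker}, is negative whenever two flat parts of a monotone graph are joined by a steep chord. We instead group the pairs $(x,\xi)$ according to the straight line through the corresponding points of the graph. A generic line crosses the graph an odd number of times, in alternating directions, and we show that its total contribution to the remainder is nonnegative. Integration over lines is classical in integral geometry; compare Banchoff and Pohl \cite{BP}. The sign comes from the hypermetric inequality for the real line \cite{DL}.

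The paper is organized as follows. Section 2 defines weak solutions and recalls Cameron's theorem. Theorem \ref{KEY} is proved in Section 3, and the contraction principle in Section 4. Section 5 contains the decay of the slope and the construction of solutions. Sections 6 and 7 treat the large-time behavior of monotone solutions and Theorem \ref{CORNER}.

\medskip
\textit{Notations.}\quad We write $h=x-\xi$ and $\jb x=(1+x^2)^{1/2}$. The chord slopes of $f,g,v$ are $F,G,V$. A function with no displayed argument is evaluated at $x$. We denote by $J_\ep$ convolution in $x$ with a nonnegative standard mollifier, and $\Lambda=(-\pa_x^2)^{1/2}$.

\section{Preliminaries}

For a bounded measurable $f$, let $\Omega_f=\{y<f(x)\}$ and
\begin{equation}\label{psi}
\psi_f(x,y)=\int_\rr\Big[\arctan\frac{y-f(\xi)}{x-\xi}+\frac{(y-f(\xi))\,\xi}{1+\xi^2}\Big]d\xi .
\end{equation}
The integral vanishes when $f\equiv0$. Subtracting that case gives
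\[
\psi_f(x,y)=-\int_\rr\int_0^{f(\xi)}\Big[\frac{x-\xi}{(x-\xi)^2+(y-s)^2}+\frac{\xi}{1+\xi^2}\Big]ds\,d\xi .
\]
Hence $\Delta\psi_f=-2\pi\,\pa_x\one_{\Omega_f}$. Thus $u_f=(-\pa_y\psi_f,\pa_x\psi_f)$ is the incompressible Darcy velocity that vanishes as $|y|\to\infty$.

Set $\Psi_f(x)=\psi_f(x,f(x))$. Up to constants depending on $R$, $\Psi_f$ is the locally uniform limit of $\int_{|\xi|<R}\arctan F\,d\xi$. So for compactly supported Lipschitz $\varphi$,
\begin{equation}\label{pair}
\int\Psi_f\,\varphi'\,dx=\lim_{R\to\infty}\int_{|\xi|<R}\int\arctan F\ \varphi'(x)\,dx\,d\xi .
\end{equation}
The contour equation \eqref{CDE} is $f_t=\pa_x\Psi_f$.

\begin{lem}\label{cont}
The function $\psi_f$ is continuous and $u_f\in L^2_{\rm loc}$, with local bounds depending only on $\|f\|_{L^\infty}$. If $f_n\to f$ boundedly a.e., then $\psi_{f_n}\to\psi_f$ locally uniformly and $u_{f_n}\to u_f$ in $L^2_{\rm loc}$. If $f$ is also Lipschitz, then for every compactly supported Lipschitz $\phi$ on $\rr^2$,
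\begin{equation}\label{flux}
\int_{\Omega_f}u_f\cdot\nabla\phi\,dx\,dy=-\int\Psi_f\,\frac d{dx}\big[\phi(x,f(x))\big]dx .
\end{equation}
\end{lem}

\begin{proof}
For $(x,y)$ in a compact set, the integrand in \eqref{psi} is bounded by $C\jb\xi^{-2}$. Dominated convergence gives the assertions on $\psi_f$. Those on $u_f$ follow from the interior $H^1$ estimate for $\Delta\psi_f=-2\pi\pa_x\one_{\Omega_f}$, applied to $\psi_f$ and to $\psi_{f_n}-\psi_f$. For a smooth stream function, \eqref{flux} is the divergence theorem. The general case follows by mollifying $\psi_f$.
\end{proof}

A bounded measurable function $f$ on $\rr\times[0,T]$ is a \emph{weak solution} if
\begin{equation}\label{WS}
\int_{\Omega_{f(t)}}\phi(t)-\int_{\Omega_{f_0}}\phi(0)=\int_0^t\int_{\Omega_{f(s)}}\big(\phi_t+u_{f(s)}\cdot\nabla\phi\big)\,dx\,dy\,ds
\end{equation}
for every $t\in[0,T]$ and every compactly supported Lipschitz $\phi$ on $\rr^2\times[0,T]$. This is the distributional form of \eqref{Darcy}. By approximation, it suffices to check it for smooth $\phi$. A global weak solution is one that has this property for every $T$.

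\begin{lem}\label{equiv}
Let $f$ be bounded, measurable, and Lipschitz in $x$ uniformly in $t$. Then $f$ is a weak solution if and only if, for every $t$,
\begin{equation}\label{WC}
f(t)=f_0+\pa_x\int_0^t\Psi_{f(s)}\,ds\qquad\text{in }\mathcal D'(\rr).
\end{equation}
\end{lem}

\begin{proof}
To obtain \eqref{WC}, take $\phi=\varphi(x)\zeta(y)$ with $\zeta=1$ on an interval containing the range of $f$, and use \eqref{flux}. Conversely, \eqref{WC} implies that $f^\ep=J_\ep f$ satisfies $f^\ep_t=\pa_xJ_\ep\Psi_f$. For smooth $\phi$ we therefore have
\[
\frac d{dt}\int_{\Omega_{f^\ep}}\phi=\int_{\Omega_{f^\ep}}\phi_t-\int J_\ep\Psi_f\ \pa_x\big[\phi(x,f^\ep,t)\big]dx .
\]
Integrate in time, let $\ep\to0$ and use \eqref{flux}.
\end{proof}

Thus the solutions of \cite{DLL} for decreasing data are weak solutions in $\KK_\infty$. Bounded classical solutions with bounded slope are also weak solutions. We shall use the following result, whose proof relies on the continuation criterion of \cite{CGSV}.

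\begin{thm}[Cameron {\cite[Theorem 1.1 and Section 2]{Cam}}]\label{CAM}
Let $f_0\in W^{1,\infty}(\rr)$ and $\beta(f_0)<1$. Then \eqref{CDE} has a global classical solution $f\in C(\rr\times[0,\infty))\cap C^1(\rr\times(0,\infty))$. It satisfies
\[
\inf f_0'\le f_x\le\sup f_0',\qquad \|f_{xx}(t)\|_{L^\infty}\le C/t,
\]
where $C$ depends only on $\beta(f_0)$ and $\|f_0'\|_{L^\infty}$. If $f_0\in C_c^\infty$, then $f\in C^1([0,\infty);H^k)$ for all $k$.
\end{thm}

The smooth solutions satisfy $\inf f_0\le f\le\sup f_0$ \cite{CG09}. The general solution in Theorem \ref{CAM} is constructed as their limit, so it is bounded as well.

Finally, Taylor's formula gives, for any $U$ with Lipschitz derivative and any $r>0$,
\begin{equation}\label{interp}
|U'(x)|\le\frac1r\max_{|s-x|\le r}|U(s)|+r\|U''\|_{L^\infty}.
\end{equation}

\section{Positivity of the Linearized Operator}

We begin with the inequality on a single line.

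\begin{lem}\label{discrete}
Let $N$ be odd, $x_1<\dots<x_N$, and $v_1,\dots,v_N\in\rr$. Then
\[
\Sigma:=\sum_{i<j}(-1)^{j-i+1}\frac{(v_j-v_i)^2}{x_j-x_i}\ge0 .
\]
\end{lem}

\begin{proof}
Put $e_i=(-1)^{i+1}$, so that $\sum e_i=1$. For $w\in\rr^N$ let
\[
T(w)=-\sum_{i<j}e_ie_j|w_j-w_i|,\qquad n(s)=\sum_{i:\,w_i>s}e_i .
\]
The distance $|w_j-w_i|$ is the measure of the set of $s$ for which exactly one of $w_i,w_j$ exceeds $s$. Since $n(s)$ is an integer,
\[
T(w)=\int_\rr n(s)\big(n(s)-1\big)\,ds\ge0 .
\]
This is the hypermetric inequality. For $w=\mathbf x=(x_1,\dots,x_N)$, the function $n$ takes only the values $0$ and $1$, so $T(\mathbf x)=0$.

For $d>0$ and $R\ge|q|/d$ one has
\[
\int_{-R}^R|q-\lambda d|\,d\lambda=R^2d+\frac{q^2}{d}.
\]
Apply this with $d=x_j-x_i$, $q=v_j-v_i$ and $R$ large. With $\mathbf v=(v_1,\dots,v_N)$ we obtain
\[
0\le\int_{-R}^RT(\mathbf v-\lambda\mathbf x)\,d\lambda=R^2\,T(\mathbf x)+\Sigma=\Sigma .\qedhere
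\]
\end{proof}

\begin{lem}\label{lines}
Let $f$ be Lipschitz, and let $v$ be Lipschitz with compact support. Then
\[
\mathcal R:=\iint_{\rr^2}V^2\,\frac{(f'(x)-F)(F-f'(\xi))}{(1+F^2)^2}\,dx\,d\xi\ge0 .
\]
\end{lem}

\begin{proof}
The integrand is bounded by $4\|f'\|_{L^\infty}^2V^2$, which is integrable on $\rr^2$. Replace $f$ by the continuous function that equals $f$ on $[-k,k]$ and is constant on each side of this interval. By dominated convergence as $k\to\infty$, we may therefore assume that $f$ is bounded. Note that
\[
\pa_xF=\frac{f'(x)-F}h,\qquad \pa_\xi F=\frac{F-f'(\xi)}h .
\]

On $\{x>\xi\}$ consider the locally Lipschitz map
\[
\Pi(x,\xi)=(\mu,c)=\big(F,\ f(x)-xF\big),
\]
which gives the slope and intercept of the secant line. Since $\pa_xc=-\xi\,\pa_xF$ and $\pa_\xi c=-x\,\pa_\xi F$, its Jacobian has absolute value $h\,|\pa_xF\,\pa_\xi F|$. The integrand of $\mathcal R$ is symmetric in $(x,\xi)$, so the area formula \cite{EG} yields
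\begin{equation}\label{area}
\mathcal R=2\iint\frac{d\mu\,dc}{(1+\mu^2)^2}\sum_{(x,\xi)\in\Pi^{-1}(\mu,c)}\frac{(v(x)-v(\xi))^2}{x-\xi}\,\sgn\big[(f'(x)-\mu)(\mu-f'(\xi))\big].
\end{equation}

Fix $\mu\ne0$ and let $q(x)=f(x)-\mu x$. The set where $q'$ vanishes or fails to exist has an image of measure zero under $q$. Hence for almost every $c$, the function $q-c$ changes sign with nonzero derivative at each of its zeros. Moreover $q$ tends to infinities of opposite signs as $x\to\pm\infty$. The zeros therefore form a finite set $x_1<\dots<x_N$, the number $N$ is odd, and the signs of $f'(x_i)-\mu$ alternate.

The set $\Pi^{-1}(\mu,c)$ consists of the pairs $(x_j,x_i)$ with $i<j$. For such a pair the sign in \eqref{area} is $(-1)^{j-i+1}$. So the sum in \eqref{area} is nonnegative by Lemma \ref{discrete}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{KEY}]
Let $D=v(x)-v(\xi)$ and $K_f=\dfrac1{h(1+F^2)}$. The integrand in \eqref{Qdef} equals $\frac12K_f\,\pa_x(D^2)$. For fixed $\xi$, the function $K_fD^2$ is Lipschitz in $x$ and tends to zero at infinity. Also
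\[
\pa_xK_f=-\frac{1-F^2+2Ff'(x)}{h^2(1+F^2)^2}.
\]
Integrating by parts in $x$, the double integral in \eqref{Qdef} becomes
\[
\frac12\int_{|\xi|<R}\int V^2\,\frac{1-F^2+2Ff'(x)}{(1+F^2)^2}\,dx\,d\xi .
\]
The integrand is bounded by $CV^2$, with $C$ depending only on $\|f'\|_{L^\infty}$. So the limit exists, and symmetrization gives
\begin{equation}\label{Qker}
Q_f(v)=\frac12\iint V^2\,\frac{1-F^2+F\,(f'(x)+f'(\xi))}{(1+F^2)^2}\,dx\,d\xi .
\end{equation}
The numerator equals
\[
1+f'(x)f'(\xi)+(f'(x)-F)(F-f'(\xi)),
\]
and Lemma \ref{lines} finishes the proof.
\end{proof}

\section{The Contraction Principle}

Our solutions do not decay at infinity, so Theorem \ref{KEY} has to be localized. For $\ell\ge1$, let $\eta=\eta_\ell$ equal $1$ on $[-\ell,\ell]$, vanish outside $[-2\ell,2\ell]$, and be linear in between.

Let $f,g$ be Lipschitz functions, bounded or not, whose slopes lie in a common interval $[-L,1/L]$. This includes any two nonincreasing Lipschitz functions. Put $v=f-g$ and $f_\tau=g+\tau v$, and let $F_\tau$ be the chord slope of $f_\tau$. Then
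\[
\arctan F-\arctan G=K\,(v(x)-v(\xi)),\qquad K=\frac1h\int_0^1\frac{d\tau}{1+F_\tau^2}.
\]
Define
\[
B_R(w,\varphi)=\int_{|\xi|<R}\int K\,(w(x)-w(\xi))\,\varphi'(x)\,dx\,d\xi .
\]
Since $1+f_\tau'(x)f_\tau'(\xi)\ge0$, Theorem \ref{KEY} gives
\begin{equation}\label{Bpos}
\lim_{R\to\infty}B_R(\eta v,\eta v)=\int_0^1Q_{f_\tau}(\eta v)\,d\tau\ge0 .
\end{equation}
The product rule gives
\begin{equation}\label{comm}
B_R(v,\eta^2v)-B_R(\eta v,\eta v)=\int_{|\xi|<R}\int K\,\Gamma\,dx\,d\xi,
\end{equation}
where
\begin{equation}\label{Gamma}
\Gamma=\eta\eta'v\,\big(v(x)-v(\xi)\big)-(\eta v)'\,\big(\eta(x)-\eta(\xi)\big)\,v(\xi).
\end{equation}

\begin{lem}\label{local}
Let $0<L\le\infty$, and let $f,g\in\KK_L$ be Lipschitz with $|f|,|g|\le A$. Then
\[
\int(\Psi_f-\Psi_g)\,(\eta^2v)'\,dx\ge-C\min\big\{1,\ \ell^{-1/2}(1+\|v\|_{L^2}^2)\big\},
\]
where $C$ depends only on $A$ and $L$. In particular, for $L=\infty$ it does not depend on the Lipschitz constants.
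\end{lem}

\begin{proof}
By \eqref{pair} and \eqref{Bpos}, it suffices to bound the limit of \eqref{comm}. Write $K=h^{-1}-K_1$, where
\[
|K_1|\le k(h)/|h|,\qquad k(h)=\min\{1,4A^2h^{-2}\}.
\]

If $K$ is replaced by $h^{-1}$, the limit of $B_R(w,\varphi)$ is the usual Dirichlet form
\[
\pi\langle\Lambda w,\varphi\rangle=\frac12\iint\frac{(w(x)-w(\xi))(\varphi(x)-\varphi(\xi))}{h^2}\,dx\,d\xi .
\]
This part therefore contributes
\[
-\frac12\iint v(x)v(\xi)\,\frac{(\eta(x)-\eta(\xi))^2}{h^2}\,dx\,d\xi .
\]
By scaling, it is bounded by $C\|v\|_{L^\infty}^2$. Since $\int\min\{\ell^{-2},h^{-2}\}\,dh=4/\ell$, it is also bounded by $2\ell^{-1}\|v\|_{L^2}^2$.

The contribution of $K_1$ is at most
\begin{equation}\label{K1}
\frac1\ell\int_{|x|<2\ell}\int k(h)\Big(|v(x)|\,|V|+|(\eta v)'(x)|\,|v(\xi)|\Big)d\xi\,dx .
\end{equation}
If $L<\infty$, then $V$ and $(\eta v)'$ are bounded. So \eqref{K1} is at most
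\[
\frac C\ell\int_{|x|<2\ell}\big(|v|+k*|v|\big)dx\le C\min\{1,\ \ell^{-1/2}\|v\|_{L^2}\}.
\]
If $L=\infty$, then $\int|v'|\le4A$ by monotonicity. Hence $\int|V(x,x-h)|\,dx\le4A$ for each $h$, and $\int|(\eta v)'|\le8A$. In this case \eqref{K1} is at most $C/\ell$.
\end{proof}

\begin{prop}\label{WSU}
Let $0<L\le\infty$, and let $f,g$ be weak solutions in $\KK_L$ on $[0,T]$. If $g_x$ is bounded on $\rr\times[0,T]$, then \eqref{contr} holds.
\end{prop}

\begin{proof}
Let $|f|,|g|\le A$ and $v=f-g$. Choose $\zeta\in C_c^\infty(\rr)$ with $\zeta=1$ on $[-A,A]$.

\textit{Step 1. The relative energy.} Let $g^\ep=J_\ep g$, so that $g^\ep_t=\pa_xJ_\ep\Psi_g$ by Lemma \ref{equiv}. We use the test function
\[
\phi=\eta(x)^2\zeta(y)\,(y-g^\ep(x,t))
\]
in the identity \eqref{WS} for $f$. With $Z(c)=\int_{-\infty}^c\zeta(y)(y-c)\,dy$, we have
\begin{align*}
\int_{\Omega_f}\phi&=\int\eta^2\Big[\frac12(f-g^\ep)^2+Z(g^\ep)\Big]dx,\\
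\int_{\Omega_f}\phi_t&=\int\eta^2\Big[-(f-g^\ep)\,g^\ep_t+\pa_tZ(g^\ep)\Big]dx .
\end{align*}
The terms containing $Z$ cancel in \eqref{WS}. Since $f(\cdot,t)$ has locally bounded variation,
\[
-\int\eta^2(f-g^\ep)\,g_t^\ep\,dx=\int J_\ep\Psi_g\ d\big[\eta^2(f-g^\ep)\big].
\]
As $\ep\to0$, $J_\ep\Psi_g\to\Psi_g$ locally uniformly in $x$, and $g^\ep_x\to g_x$ boundedly a.e. We obtain
\begin{equation}\label{rel}
\frac12\int\eta^2v(t)^2\,dx-\frac12\int\eta^2v(0)^2\,dx=\int_0^tI(f(s),g(s))\,ds,
\end{equation}
where
\[
I(f,g)=\int_{\Omega_f}u_f\cdot\nabla\big[\eta^2\zeta(y)(y-g)\big]\,dx\,dy+\int\Psi_g\ d\big[\eta^2(f-g)\big].
\]

\textit{Step 2. Estimate of $I$.} Fix a time. If $f$ is Lipschitz, then \eqref{flux} gives
\[
I(f,g)=-\int(\Psi_f-\Psi_g)(\eta^2v)'\,dx,
\]
and Lemma \ref{local} yields
\begin{equation}\label{Ibound}
I(f,g)\le C\min\{1,\ \ell^{-1/2}(1+\|v\|_{L^2}^2)\}.
\end{equation}
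If $f$ is only monotone, apply \eqref{Ibound} to $J_\delta f\in\KK_\infty$, with $C$ independent of $\delta$. By Lemma \ref{cont} and the continuity of $\Psi_g$, we have $I(J_\delta f,g)\to I(f,g)$. Also $\|J_\delta f-f\|_{L^2}\to0$, since $f$ is bounded and monotone. So \eqref{Ibound} holds in all cases.

\textit{Step 3. Removal of the cut-off.} We may assume $v(0)\in L^2$. Using the first bound in \eqref{Ibound} and letting $\ell\to\infty$ in \eqref{rel}, we get
\[
\|v(t)\|_{L^2}^2\le\|v(0)\|_{L^2}^2+2CT .
\]
The second bound in \eqref{Ibound} now tends to zero uniformly in time. Letting $\ell\to\infty$ once more gives \eqref{contr}.
\end{proof}

\section{Global Solutions}

The maximum principle for the slope is due to \cite{CCGS,DLL,Cam}. We need a quantitative version that does not depend on the initial slope.

\begin{lem}\label{decay}
Let $f_0\in C_c^\infty$, $\beta(f_0)<1$ and $\sup f_0-\inf f_0\le H$. Let $f$ be the solution in Theorem \ref{CAM}, and put $M(t)=\max f_x(t)$ and $m(t)=\max(-f_x(t))$. Then, with the convention $1/0=\infty$,
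\[
\frac1{M(t)}\ge\frac1{M(0)}+\frac t{16H},\qquad \frac1{m(t)}\ge\frac1{m(0)}+\frac t{16H}.
\]
\end{lem}

\begin{proof}
Since $-f$ is also a solution, it suffices to treat $M$, and we may assume $M>0$. Differentiating $f_t=PV\int\pa_xF\,(1+F^2)^{-1}d\xi$ gives
\[
f_{xt}=f_{xx}\,PV\int\frac{d\xi}{h(1+F^2)}-2\,PV\int\frac{(f_x-F)(1+Ff_x)}{h^2(1+F^2)^2}\,d\xi .
\]
As in \cite{CG09}, $M$ is locally Lipschitz, and for almost every $t$ its derivative is the value of $f_{xt}$ at a maximum point $x$ of $f_x$. Hence
\[
M'=-2\int\frac{(M-F)(1+MF)}{h^2(1+F^2)^2}\,d\xi .
\]
The integrand is nonnegative, because $-m\le F\le M$ and $mM<1$. We also know that $|F|\le H/|h|$.

\textit{Case $M\le2$.} For $|h|\ge8H/M$ we have $|F|\le M/8$. Therefore $M-F\ge7M/8$, $1+MF\ge1/2$ and $(1+F^2)^2\le7/6$. The integrand is at least $3M/(8h^2)$ on this region, and so $M'\le-3M^2/(16H)$.

\textit{Case $M>2$.} Now $m<1/2$. Take $\xi=x+r$ with $r>0$. The slope $F$ tends to $M$ as $r\to0$ and to $0$ as $r\to\infty$. Let $r_0$ be the largest $r$ with $F=1$; then $r_0\le H$. For $r_0\le r\le2r_0$,
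\[
1\ge F\ge\frac{r_0-m(r-r_0)}r\ge\frac14 .
\]
On this interval the integrand is at least $M^2/(32r^2)$, so its integral is at least $M^2/(64H)$. The same argument applies to $\xi=x-r$. Hence $M'\le-M^2/(16H)$.

In both cases $(1/M)'\ge1/(16H)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}, except (iii)]
\textit{Step 1. Existence.} We may assume $H>0$ and $\inf f_0\le0\le\sup f_0$. Let $M_0=\sup f_0'$ and $m_0=\sup(-f_0')$. If $f_0$ is not Lipschitz, set $M_0=0$ and $m_0=\infty$. Take $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ near $0$, and define
\[
f_0^n=\Big(1-\frac1n\Big)\chi\Big(\frac x{R_n}\Big)J_{1/n}f_0 .
\]
We have $\beta(J_{1/n}f_0)\le1$, and the cut-off enlarges the two extreme slopes by at most $CH/R_n$. So we can choose $R_n\ge n$ such that $\beta(f_0^n)<1$. Then $f_0^n\to f_0$ a.e., the oscillation of $f_0^n$ is at most $H$, and
\[
\limsup_n\,\max(f^n_0)'\le M_0,\qquad\limsup_n\,\max\big(-(f_0^n)'\big)\le m_0 .
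\]

Let $f^n$ be the corresponding smooth solutions. They satisfy $|f^n|\le H$ and, by Lemma \ref{decay}, $|f^n_x|\le16H/t$. The functions $\Psi_{f^n}$ are locally bounded, uniformly in $n$. Applying \eqref{interp} to $U=\int_s^t\Psi_{f^n}$ shows that the $f^n$ are equicontinuous on compact subsets of $\rr\times(0,\infty)$. A subsequence converges there to a function $f$, and we set $f(\cdot,0)=f_0$. By Lemma \ref{cont} and dominated convergence, $f$ satisfies \eqref{WS}. Lemma \ref{decay} gives
\begin{equation}\label{slopes}
-\Big(\frac1{m_0}+\frac t{16H}\Big)^{-1}\le f_x(x,t)\le\Big(\frac1{M_0}+\frac t{16H}\Big)^{-1}.
\end{equation}
Thus $f$ lies in every class $\KK_L$ that contains $f_0$, and $|f_x|\le16H/t$. If $f_0$ is Lipschitz, then $f_x$ is bounded up to $t=0$.

\textit{Step 2. Contraction and uniqueness.} For $L<\infty$, \eqref{contr} is Proposition \ref{WSU}. Let $L=\infty$, and let $f,g$ be any two weak solutions in $\KK_\infty$. Let $g^\delta$ be the solution from Step 1 with data $J_\delta g_0$. It is monotone and has bounded slope. Applying Proposition \ref{WSU} to the pairs $(f,g^\delta)$ and $(g,g^\delta)$ gives
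\[
\|f(t)-g(t)\|_{L^2}\le\|f_0-J_\delta g_0\|_{L^2}+\|g_0-J_\delta g_0\|_{L^2}.
\]
Letting $\delta\to0$ proves \eqref{contr}, and hence uniqueness.

\textit{Step 3. Regularity.} Fix $t_0>0$. By \eqref{slopes}, $f(t_0)\in W^{1,\infty}$ and $\beta(f(t_0))<1$. The classical solution given by Theorem \ref{CAM} with data $f(t_0)$ is a weak solution in $\KK_L$. By Step 2 it coincides with $f(t_0+\cdot)$. Since $t_0$ is arbitrary, (ii) follows.
\end{proof}

\section{Large-Time Behavior of Monotone Solutions}

We now prove Theorem \ref{MAIN} (iii). Here $H=a-b$, and we may assume $H>0$. Let
\[
P_t(x)=\frac t{\pi^2t^2+x^2}
\]
be the kernel of $e^{-\pi t\Lambda}$. We show that
\begin{equation}\label{rate}
\|f(t)-P_t*f_0\|_{L^\infty}\le C\,\frac{H^2}t\sqrt{\log(2+t/H)} .
\end{equation}

Separating the linear part of $\arctan F$, we write the equation as
\[
f_t+\pi\Lambda f=-\pa_x\mathcal N,\qquad\mathcal N=\int(F-\arctan F)\,d\xi .
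\]
Let $S=16H/t$. We have
\[
|F-\arctan F|\le|F|\min\{1,S^2,H^2h^{-2}\},\qquad|F|\le S,\qquad\int|F(x,x-h)|\,dx\le H,
\]
the last bound by monotonicity. Therefore
\[
\|\mathcal N(t)\|_{L^1}\le4H^2\min\{1,S\},\qquad\|\mathcal N(t)\|_{L^\infty}\le4HS^2 .
\]
Duhamel's formula applies to the bounded smooth function $J_\ep f$. Letting $\ep\to0$ in it gives
\[
P_t*f_0-f(t)=\pa_xU,\qquad U=\int_0^tP_{t-s}*\mathcal N(s)\,ds .
\]
Using the $L^1$ bound for $s<t/2$ and the $L^\infty$ bound for $s>t/2$, we find
\[
\|U\|_{L^\infty}\le C\,\frac{H^3}t\log(2+t/H).
\]
On the other hand,
\[
\|U_{xx}\|_{L^\infty}\le\|f_x(t)\|_{L^\infty}+H\|P_t\|_{L^\infty}\le17H/t .
\]
Optimizing $r$ in \eqref{interp} gives \eqref{rate}.

The function $U$ is integrable and Lipschitz, so it tends to zero at infinity. By \eqref{interp}, so does $U_x$. Hence $f(t)$ has the same limits $a,b$ as $P_t*f_0$.

Finally, let $f_*=a\one_{x<0}+b\one_{x>0}$. The difference $f_0-f_*$ is bounded and tends to zero at infinity, so $P_t*(f_0-f_*)\to0$ uniformly. Since
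\[
P_t*f_*=\frac{a+b}2-\frac{a-b}\pi\arctan\frac x{\pi t},
\]
the proof of Theorem \ref{MAIN} is complete. \qed

\section{Corners and Self-Similar Solutions}

We first check that \eqref{REN} is meaningful. Let $f\in\LL_L$ satisfy $|f-f_0|\le E\jb x^{3/4}$. For $|\xi|\ge\max\{1,2|x|\}$,
\begin{equation}\label{far}
\Big|\frac1{z_f(\xi)-z_f(x)}-\frac1{z_{f_0}(\xi)}\Big|\le C\,\frac{|x|+E|\xi|^{3/4}}{\xi^2},
\end{equation}
with $C=C(L)$. Also
\[
\pa_x\arctan F=-\im\frac{z_f'(x)}{z_f(\xi)-z_f(x)}.
\]
It follows that the integral
\begin{equation}\label{tPsi}
\widetilde\Psi_f(x)=\int\Big[\arctan F(x,\xi)-\arctan F(0,\xi)+\one_{|\xi|>1}\im\frac{z_f(x)-z_f(0)}{z_{f_0}(\xi)}\Big]d\xi
\end{equation}
converges absolutely. Splitting it at $|\xi|=2\jb x$, we get
\begin{equation}\label{growth}
|\widetilde\Psi_f(x)|\le C(1+E)\jb x^{3/2}.
\end{equation}
Equation \eqref{REN} is $f_t=\pa_x\widetilde\Psi_f$.

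\begin{lem}\label{uniq}
Two solutions of \eqref{REN} in $\LL_L$ with the same data coincide.
\end{lem}

\begin{proof}
Let $f,g$ be two such solutions, $v=f-g$, $\ell\ge2$ and $0\le t\le T$. Constants may depend on $L$, $T$ and $C_T$. Mollifying in $x$, as in Lemma \ref{equiv}, we obtain
\begin{align*}
-\frac12\frac d{dt}\int\eta^2v^2\,dx&=\int(\widetilde\Psi_f-\widetilde\Psi_g)(\eta^2v)'\,dx\\
&=\lim_{R\to\infty}\Big[B_R(v,\eta^2v)+\re c_R\int\eta\eta'v^2\,dx\Big].
\end{align*}
By \eqref{Bpos} and \eqref{comm}, it remains to estimate the integral of $K\Gamma$ together with the last term. We use
\[
K=\int_0^1\re\frac{d\tau}{z_{f_\tau}(x)-z_{f_\tau}(\xi)},\qquad|K|\le\frac1{|h|},\qquad|\pa_xK|\le\frac C{h^2}.
\]

\textit{The region $|\xi|>4\ell$.} Here $\Gamma=\eta\eta'v^2-v(\xi)(\eta^2v)'$. By \eqref{far},
\[
\Big|\int_{4\ell<|\xi|<R}K\,d\xi+\re c_R\Big|\le C+|c_{4\ell}|\le C\log\ell\qquad(|x|\le2\ell).
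\]
In the second term of $\Gamma$ we integrate by parts in $x$. Thus this region and the term containing $c_R$ together contribute at most
\[
C\,\frac{\log\ell}\ell\int_{|x|<2\ell}v^2+C\int_{|x|<2\ell}|v|\,dx\int_{|\xi|>4\ell}\frac{|v(\xi)|}{\xi^2}\,d\xi .
\]

\textit{The region $|\xi|<4\ell$.} Here $|h|<6\ell$. The first term of $K\Gamma$, see \eqref{Gamma}, is bounded by
\[
\frac{|v(x)|}\ell\,\min\Big\{C,\ \frac{|v(x)|+|v(\xi)|}{|h|}\Big\}.
\]
We use the first bound for $|h|<1$ and the second for $|h|>1$.

The second term contains the kernel $\widetilde K=K\,(\eta(x)-\eta(\xi))$, for which $|\widetilde K|\le1/\ell$ and $|\pa_x\widetilde K|\le C/(\ell|h|)$. Split it with a Lipschitz cut-off in $h$ into parts supported in $|h|\le2$ and in $|h|\ge1$. On the first part use $|(\eta v)'|\le C$. On the second part integrate by parts in $x$. Since $\int_{1<|h|<6\ell}|h|^{-1}dh\le C\log\ell$, the whole region contributes at most
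\[
\frac C\ell\int_{|x|<4\ell}|v|+C\,\frac{\log\ell}\ell\int_{|x|<4\ell}v^2 .
\]

Now let $Y(\ell)=\sup_{t\le T}\int_{|x|<\ell}v^2\,dx$. Suppose that $Y(\ell)\le C\ell^s$ for all $\ell\ge2$, where $0\le s<3$. The Cauchy--Schwarz inequality on dyadic intervals gives
\[
\int_{|x|<4\ell}|v|\le C\ell^{(s+1)/2},\qquad\int_{|\xi|>4\ell}\frac{|v|}{\xi^2}\le C\ell^{(s-3)/2}.
\]
Since $v(0)=0$, the preceding estimates yield
\[
Y(\ell)\le C\big(\ell^{(s-1)/2}+\ell^{s-1}\log\ell\big).
\]
The assumption holds with $s=5/2$ by the definition of a solution. It therefore holds with $s=7/4$, and then with $s=4/5$. One more application gives $Y(\ell)\to0$ as $\ell\to\infty$. Hence $v=0$.
\end{proof}

\begin{lem}\label{compact}
Let $f^n$ be solutions in $\LL_L$ with data $f_0^n$, each defined with its own $c_R[f_0^n]$. If $f_0^n\to f_0$ locally uniformly, then $f^n$ converges locally uniformly to a solution in $\LL_L$ with data $f_0$.
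\end{lem}

\begin{proof}
Let $E_n(t)=\sup_x\jb x^{-3/4}|f^n(x,t)-f^n_0(x)|$. Apply \eqref{interp} to $U=\int_0^t\widetilde\Psi_{f^n}$ with $r=\jb x^{3/4}$. By \eqref{growth},
\[
E_n(t)\le C+C\int_0^t(1+E_n(s))\,ds,\qquad C=C(L).
\]
So $E_n$ is bounded on $[0,T]$, uniformly in $n$. By \eqref{interp} and \eqref{growth} again, the $f^n$ are locally equicontinuous on $\rr\times[0,\infty)$. Along a convergent subsequence, \eqref{far} allows us to pass to the limit in \eqref{tPsi} by dominated convergence. Every limit point is thus a solution with data $f_0$. By Lemma \ref{uniq}, the whole sequence converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CORNER}]
Uniqueness is Lemma \ref{uniq}. For existence, let $f_0^n\in\KK_L$ equal $f_0$ on $[-n,n]$ and be constant on each side of this interval. Let $\bar f^n$ be the solution given by Theorem \ref{MAIN}. The limit $c^n=\lim_{R\to\infty}c_R[f_0^n]$ exists, and
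\[
f^n(x,t)=\bar f^n(x+t\re c^n,\,t)+t\im c^n
\]
solves \eqref{REN} with data $f^n_0$. Lemma \ref{compact} produces the solution $f$. By \eqref{slopes}, this construction does not depend on the choice of $L$.

Next we consider scaling. For $\lambda>0$ let $f_0^\lambda(x)=\lambda^{-1}f_0(\lambda x)$. Then
\[
c_{\lambda R}[f_0]=c_\lambda[f_0]+c_R[f_0^\lambda].
\]
Hence $\lambda^{-1}f(\lambda x,\lambda t)$ solves \eqref{REN} for the data $f_0^\lambda$, apart from an additional uniform translation with coefficient $c_\lambda=c_\lambda[f_0]$. This translation is removed by setting
\[
f^\lambda(x,t)=\lambda^{-1}f(\lambda x-\lambda t\re c_\lambda,\,\lambda t)-t\im c_\lambda .
\]
The change of frame shifts the interval $|\xi|<R$ by a bounded amount. On compact sets this alters the bracket in \eqref{REN} by a function of time plus $O(1/R)$, so it has no effect in the limit. Therefore $f^\lambda$ is the solution with data $f_0^\lambda$.

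If $f_0$ is a corner, then $f_0^\lambda=f_0$ and $c_\lambda=\kappa\log\lambda$. By uniqueness $f^\lambda=f$. Evaluating this identity at time $1$ gives the formula in (i), with $\Phi=f(\cdot,1)$. If $1+p_-p_+>0$, then $\beta(f_0^n)<1$. Both $\beta(f_0^n)$ and $\|(f_0^n)'\|_{L^\infty}$ are independent of $n$. By uniqueness, $\bar f^n$ is the solution in Theorem \ref{CAM}. Thus $f^n_{xx}(\cdot,1)$ is bounded uniformly in $n$, and $\Phi''$ is bounded.

Under the assumption of (ii), $f_0^\lambda$ converges locally uniformly, as $\lambda\to\infty$, to the corner with slopes $p_\pm$. Lemma \ref{compact} gives $f^\lambda(\cdot,1)\to\Phi$ locally uniformly, which is (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMW} H. Abels, B.-V. Matioc and C. Walker, Well-posedness of the gravity-driven Muskat problem in the critical Besov space $B^{1+1/p}_{p,1}(\rr)$, arXiv:2612.15014.

\bibitem{AN} T. Alazard and Q.-H. Nguyen, Endpoint Sobolev theory for the Muskat equation, \emph{Comm. Math. Phys.} 397 (2023), 1043--1102.

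\bibitem{BP} T. F. Banchoff and W. F. Pohl, A generalization of the isoperimetric inequality, \emph{J. Differential Geom.} 6 (1971), 175--192.

\bibitem{Cam} S. Cameron, Global well-posedness for the two-dimensional Muskat problem with slope less than 1, \emph{Anal. PDE} 12 (2019), 997--1022; arXiv:1704.08401.

\bibitem{CCFG} A. Castro, D. C\'ordoba, C. Fefferman and F. Gancedo, Breakdown of smoothness for the Muskat problem, \emph{Arch. Ration. Mech. Anal.} 208 (2013), 805--909.

\bibitem{CCFGL} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and M. L\'opez-Fern\'andez, Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves, \emph{Ann. of Math.} 175 (2012), 909--948.

\bibitem{CNX} K. Chen, Q.-H. Nguyen and Y. Xu, The Muskat problem with $C^1$ data, \emph{Trans. Amer. Math. Soc.} 375 (2022), 3039--3060.

\bibitem{CCGS} P. Constantin, D. C\'ordoba, F. Gancedo and R. M. Strain, On the global existence for the Muskat problem, \emph{J. Eur. Math. Soc.} 15 (2013), 201--227.

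\bibitem{CGSV} P. Constantin, F. Gancedo, R. Shvydkoy and V. Vicol, Global regularity for 2D Muskat equations with finite slope, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017), 1041--1074.

\bibitem{CG07} D. C\'ordoba and F. Gancedo, Contour dynamics of incompressible 3-D fluids in a porous medium with different densities, \emph{Comm. Math. Phys.} 273 (2007), 445--471.

\bibitem{CG09} D. C\'ordoba and F. Gancedo, A maximum principle for the Muskat problem for fluids with different densities, \emph{Comm. Math. Phys.} 286 (2009), 681--696.

\bibitem{CL} D. C\'ordoba and O. Lazar, Global well-posedness for the 2D stable Muskat problem in $H^{3/2}$, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021), 1315--1351.

\bibitem{DLL} F. Deng, Z. Lei and F. Lin, On the two-dimensional Muskat problem with monotone large initial data, \emph{Comm. Pure Appl. Math.} 70 (2017), 1115--1145.

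\bibitem{DL} M. Deza and M. Laurent, \emph{Geometry of Cuts and Metrics}, Springer, 1997.

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{GGHP} E. Garc\'ia-Ju\'arez, J. G\'omez-Serrano, S. V. Haziot and B. Pausader, Desingularization of small moving corners for the Muskat equation, arXiv:2305.05046.

\bibitem{GGNP} E. Garc\'ia-Ju\'arez, J. G\'omez-Serrano, H. Q. Nguyen and B. Pausader, Self-similar solutions for the Muskat equation, \emph{Adv. Math.} 399 (2022), 108294.

\bibitem{Muskat} M. Muskat, Two fluid systems in porous media. The encroachment of water into an oil sand, \emph{Physics} 5 (1934), 250--264.

\bibitem{ST} P. G. Saffman and G. Taylor, The penetration of a fluid into a porous medium or Hele-Shaw cell containing a more viscous liquid, \emph{Proc. Roy. Soc. London Ser. A} 245 (1958), 312--329.

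\bibitem{XCCHN} Y. Xu, S. Cameron, K. Chen, R. Hu and Q.-H. Nguyen, The Muskat problem with a large slope, \emph{J. Funct. Anal.} 290 (2026), 111257.

\end{thebibliography}

\end{document}
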